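\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tq}{\widetilde q}
\newcommand{\tr}{\widetilde r}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Inhomogeneous Strichartz estimates]
{Inhomogeneous Strichartz estimates for the Schr\"odinger equation
with a time exponent below two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inhomogeneous Strichartz estimate in the range of exponents left open by Foschi and Vilela. We find three new necessary conditions, which take effect when one of the time exponents is less than $2$. For $n\ge5$ we prove estimates that match two of them. In particular, for $n\ge5$ the range is determined up to its boundary whenever no exponent on the right side of the estimate exceeds an exponent on the left.
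\end{abstract}

\maketitle

\section{Introduction}

The solution of the Cauchy problem
\[
iu_t+\Delta u=F,\qquad u(\cdot,0)=f,\qquad (x,t)\in\R^n\times\R,
\]
is the sum of the free wave $e^{it\Delta}f$ and a Duhamel term. The $L^2\to L^q_tL^r_x$ estimates for the free wave are completely known \cite{KT}. For the Duhamel term we write
\[
TF(t)=\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds
\]
and ask for which exponents in $[1,\infty]$ the estimate
\begin{equation}\label{inhomo}
\|TF\|_{L^q_tL^r_x}\le C\|F\|_{L^{\tq'}_tL^{\tr'}_x}
\end{equation}
holds. By translation in time, it makes no difference if the integral starts at $0$. Scaling and translation invariance force
\begin{equation}\label{scale}
\frac1q+\frac1{\tq}=\frac n2\Big(1-\frac1r-\frac1{\tr}\Big)\le1 .
\end{equation}
Apart from the pair $(\infty,2)$, it is also necessary that
\begin{equation}\label{accept}
\frac1q<n\Big(\frac12-\frac1r\Big),\qquad \frac1{\tq}<n\Big(\frac12-\frac1{\tr}\Big).
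\end{equation}

\subsection{The gap}
Let $n\ge3$. By duality we may assume $r\le\tr$. We set
\[
\cD=\frac{n-1}r-\frac n{\tr}.
\]
Following work of Cazenave and Weissler \cite{CW} and Kato \cite{K}, Foschi \cite{F} proved \eqref{inhomo} under \eqref{scale}, \eqref{accept}, $1/q+1/\tq<1$ and $\cD\le1/r$. Vilela \cite{V} independently obtained an almost identical result. In the other direction, their examples show that one must have $1/r-1/\tr\le1/n$ and
\begin{equation}\label{foschi}
\cD\le\frac1r+\frac2q .
\end{equation}
Some boundary cases were treated later \cite{KS,BCL}. Lee and Seo \cite{LS} reached spatial exponents with $\cD>1/r$ for the variant of \eqref{inhomo} in which the time norm is taken first. We know of no published estimate \eqref{inhomo} with $\cD>1/r$, and this is the range considered here.

\subsubsection*{\textbf{Necessary conditions}}
Our first result shows that the known conditions are far from sufficient.

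\begin{thm}\label{nec}
Let $n\ge3$ and $r>2$. If \eqref{inhomo} holds, then
\begin{align}
\cD&\le\frac1{\tq},\label{n1}\\
\cD&\le\frac14+\frac1{2\tq},\label{n2}\\
\cD&<\frac34-\frac1{2r},\label{n3}\\
\cD&\le\frac13+\frac1{3r}+\frac2{3q}.\label{n4}
\end{align}
\end{thm}

Condition \eqref{n1} comes from a source of short duration, like the one used for time-space norms in \cite[Section 4]{LS}, and we claim no novelty for it. The other three improve on \eqref{n1} and \eqref{foschi} in the gap only when $\tq<2$. They come from sources placed on a train track, a configuration known from the distance set problem \cite{KaT,GIOW}.

None of the five conditions is redundant. Under \eqref{scale}, as the ratio $(\frac1{\tq}-\frac12)/(\frac12-\frac1r)$ increases, the strongest of them is successively \eqref{n1}, \eqref{n2}, \eqref{n3}, \eqref{n4} and \eqref{foschi}. The changes occur at the values $0$, $1$, $n-\frac32$ and $n-1$.

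\subsubsection*{\textbf{Sufficiency part}}
The next theorem shows that \eqref{n1}, \eqref{n2} and \eqref{n3} are sharp.

\begin{thm}\label{suff}
Let $n\ge5$. Assume \eqref{scale}, $1/q+1/\tq<1$ and
\begin{equation}\label{side}
\frac1{\tq}-\frac12\le\frac{2n-5}4\Big(\frac12-\frac1r\Big).
\end{equation}
Then \eqref{inhomo} holds if
\begin{equation}\label{cond}
\frac1r<\cD<\min\Big\{\frac1{\tq},\ \frac14+\frac1{2\tq},\ \frac34-\frac1{2r}\Big\}.
\end{equation}
The same is true for $n=4$ if in addition $r<8/3$.
\end{thm}

When $n\ge5$ and $r>2$, the inequality $\tq'\le r$ implies \eqref{side}. It also makes the third term in \eqref{cond} superfluous. Together with Foschi's theorem this gives the following.

\begin{cor}\label{cor}
Let $n\ge5$, $r\le\tr$ and $\tq'\le r$. Assume \eqref{scale}, \eqref{accept} and $1/q+1/\tq<1$. Then \eqref{inhomo} holds if
\[
\frac{n-1}r-\frac n{\tr}<\min\Big\{\frac1{\tq},\ \frac14+\frac1{2\tq}\Big\},
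\]
and it fails if the left side is larger than the right side.
\end{cor}

The corollary and its dual cover the case $\max(\tq',\tr')\le\min(q,r)$. This includes the case $q\le r$, $\tq\le\tr$, in which \eqref{inhomo} implies the time-space estimate of \cite{LS}. Taking $\tq=r'$, we also see that for $n\ge5$, $\cD>1/r$ and $1/r+1/\tr>1-2/n$, the strict inequality \eqref{n3} is necessary and sufficient for \eqref{inhomo} to hold with some $q,\tq$.

We do not solve the problem completely. We prove no estimate for $n=3$, only a part of the expected range for $n=4$, and nothing when \eqref{side} fails. In particular we do not know whether \eqref{n4} is sharp. We conjecture that for all $n\ge3$ the five conditions describe the gap up to its boundary.

\smallskip

The proof separates two ways in which $TF$ can be large. Many wave packets may pass through the same place, and the packets that do so may interfere constructively. We control the first effect by an $L^2$ estimate for local averages of $|TF|^2$. It is in the spirit of C\'ordoba's Kakeya estimate \cite{Co}, and it uses the explicit kernel of $e^{it\Delta}$. We control the second by the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW}, which was found independently by Du and Zhang. Combining refined decoupling with an incidence bound is a known strategy; see \cite{GIOW,WW}.

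These two estimates are proved in Section \ref{sec2}. Theorem \ref{suff} is deduced from them in Section \ref{sec3}, and Section \ref{sec4} contains the examples. We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on $n$, on the exponents and on $\varepsilon$. Throughout, $J=[2,4]$.

\section{Preliminaries}\label{sec2}

Let $\varphi(x)=e^{-|x|^2/2}$ and
\[
g_t(x)=|e^{it\Delta}\varphi(x)|^2=(1+4t^2)^{-n/2}e^{-|x|^2/(1+4t^2)} .
\]
For $f_1,f_2\in L^2$ we define
\[
\cM(f_1,f_2)(\cdot,t)=\big(e^{it\Delta}f_1\,\overline{e^{it\Delta}f_2}\big)*g_t .
\]
Thus $\cM f:=\cM(f,f)$ measures the mass of $e^{it\Delta}f$ on unit balls.

We identify $L=(x_0,\xi)\in\R^{2n}$ with the line $L(t)=x_0+2t\xi$. For a Schwartz function $\phi$ let $\phi_L(x)=e^{i\xi\cdot x}\phi(x-x_0)$. Then
\begin{equation}\label{packet}
e^{it\Delta}\phi_L(x)=e^{i\xi\cdot x-it|\xi|^2}(e^{it\Delta}\phi)(x-L(t)).
\end{equation}
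Put $Vf(L)=\langle f,\varphi_L\rangle=\langle e^{it\Delta}f,e^{it\Delta}\varphi_L\rangle$. By \eqref{packet} and Plancherel's theorem in $\xi$, with $L(t)$ held fixed,
\begin{equation}\label{husimi}
\int Vf_1(L)\overline{Vf_2(L)}\,h(L(t))\,dL=(2\pi)^n\int\cM(f_1,f_2)(x,t)h(x)\,dx .
\end{equation}

We start with a weighted form of the endpoint Strichartz estimate.

\begin{lem}\label{hardy}
Let $0<\sigma<n-2$ and $\frac1\rho=\frac12-\frac{2+\sigma}{2n}$. Then for all $y\in\R^n$ and $t\in\R$,
\[
\int\Big|\int e^{i(t-s)\Delta}F(s)\,ds\Big|^2\frac{dx}{|x-y|^{\sigma}}
\lesssim\int\|F(s)\|_{\rho'}^2\,\frac{ds}{|t-s|^{\sigma}} .
\]
\end{lem}

\begin{proof}
We may take $y=0$ and $t=0$. Expanding the square in the kernel of $e^{-is\Delta}$, we get
\[
e^{-is\Delta}F(s)(x)=e^{-i|x|^2/4s}\,\widehat{G_s}(x),\qquad |G_s(z)|=c|s|^{n/2}|F(-2sz,s)|.
\]
With $\theta=1/(4s)$, the inner integral is therefore the Fourier transform of
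$h=\int e^{i\theta\Delta}(4s^2G_s)\,d\theta$. The left side equals $c\|h\|^2_{\dot H^{-\sigma/2}}$.

The endpoint estimate of Keel and Tao \cite{KT} and the Sobolev embedding give
$\|e^{i\theta\Delta}g\|_{L^2_\theta L^\rho_x}\lesssim\|g\|_{\dot H^{\sigma/2}}$. By duality,
\[
\|h\|_{\dot H^{-\sigma/2}}^2\lesssim\int s^4\|G_s\|_{\rho'}^2\,d\theta\sim\int s^2\|G_s\|^2_{\rho'}\,ds .
\]
It remains to note that $\|G_s\|_{\rho'}=c|s|^{-1-\sigma/2}\|F(s)\|_{\rho'}$.
\end{proof}

For an interval $I\subset[0,1]$ let $f_I=\int_Ie^{-is\Delta}F(s)\,ds$. If $0\le t\le4$, then $g_t*|\cdot|^{-\sigma}\lesssim|\cdot|^{-\sigma}$. So \eqref{husimi} and Lemma \ref{hardy} give, for such $t$ and all $y$,
\begin{equation}\label{hardy2}
\int|Vf_I(L)|^2|L(t)-y|^{-\sigma}\,dL\lesssim\dist(t,I)^{-\sigma}\|F\|^2_{L^2(I;L^{\rho'})} .
\end{equation}

The following estimate of Kakeya type is the main step. It involves no localization in space or in frequency.

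\begin{prop}\label{kakeya}
Let $n\ge4$, $f=\int_0^1e^{-is\Delta}F(s)\,ds$ and $\frac1m=\frac14-\frac{2+\sigma}{4n}$. Then
\begin{alignat}{2}
\sup_{t\in J}\|\cM f(\cdot,t)\|_2&\lesssim\|F\|^2_{L^2_tL^{m'}_x}&\qquad&\text{if }0<\sigma<1,\label{ka}\\
\|\cM f\|_{L^2(\R^n\times J)}&\lesssim\|F\|^2_{L^4_tL^{m'}_x}&&\text{if }1<\sigma<\tfrac32 .\label{kb}
\end{alignat}
\end{prop}

\begin{proof}
We may assume that all forcing terms below are bounded and supported in sets of finite measure. Let $\delta\le1/4$ be dyadic. For dyadic intervals $I,I'\subset[0,1]$ of length $\delta$, write $I\sim I'$ if they are at positive distance and their parents are adjacent. As $\delta$ varies, the squares $I\times I'$ tile $[0,1]^2$ up to a null set. Hence $\cM f=\sum_\delta B_\delta(F,F)$, where
\[
B_\delta(F_1,F_2)=\sum_{I\sim I'}\cM(f_{1,I},f_{2,I'}).
\]
Let $\mathcal Q_t=\int B_\delta(F_1,F_2)\overline{B_\delta(F_3,F_4)}\,dx$, and let $\rho$ be as in Lemma \ref{hardy}. Put
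\[
\Pi_a=\|F_1\|_{L^a_tL^{\rho'}_x}\|F_2\|_{L^a_tL^{\rho'}_x}\|F_3\|_{L^a_tL^1_x}\|F_4\|_{L^a_tL^1_x}.
\]
We claim that, for the values of $\sigma$ in \eqref{ka} and \eqref{kb} respectively,
\begin{equation}\label{claim}
\sup_{t\in J}|\mathcal Q_t|\lesssim\delta^{1-\sigma}\,\Pi_2,\qquad
\Big|\int_J\mathcal Q_t\,dt\Big|\lesssim\delta^{\frac32-\sigma}\log(1/\delta)\,\Pi_4 .
\end{equation}
The left sides do not change if $(F_1,F_2)$ and $(F_3,F_4)$ are exchanged. Since $1/m=1/(2\rho)$, multilinear complex interpolation then gives \eqref{claim} with all four functions measured in $L^a_tL^{m'}_x$. Taking $F_i=F$ and summing over $\delta$ yields \eqref{ka} and \eqref{kb}. So it is enough to prove \eqref{claim}.

\smallskip
\noindent\textit{The kernel.}
Let $K_t$ be the kernel of $e^{it\Delta}$. The function $B_\delta(F_3,F_4)$ is the integral of $F_3(y,s)\overline{F_4(y',s')}\,k$ over $y,y'\in\R^n$ and $(s,s')\in\bigcup_{I_3\sim I_4}I_3\times I_4$, where
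\[
k(\cdot,t)=\big(K_{t-s}(\cdot-y)\overline{K_{t-s'}(\cdot-y')}\big)*g_t .
\]
Fix $(y,s)$ and $(y',s')$, so that $|s-s'|\sim\delta$. Let $\ell$ be the affine function with $\ell(s)=y$ and $\ell(s')=y'$. Given a line $L$, put $P=L-\ell$. At the point $x=L(t)+v$ we have
\[
\frac{|x-y|^2}{t-s}-\frac{|x-y'|^2}{t-s'}=A(t)|v|^2+2A(t)P(t)\cdot v+\Phi(t)+\text{const},
\]
where the constant does not depend on $v$ or $t$, and
\[
A(t)=\frac1{t-s}-\frac1{t-s'},\qquad \Phi(t)=\frac{|P(s)|^2}{t-s}-\frac{|P(s')|^2}{t-s'} .
\]
On $J$ we have $|A|\sim\delta$ and $|A'|\lesssim\delta$. Computing the Gaussian integral in $v$, we find
\[
k(L(t),t)=h(t)e^{i\Phi(t)/4},\qquad h(t)=a(t)e^{-b(t)\delta^2|P(t)|^2}.
\]
Here $a$ and $b$ are uniformly bounded in $C^1(J)$, and $\operatorname{Re}b\ge c>0$. In particular,
\begin{equation}\label{k1}
|k(L(t),t)|\lesssim\delta^{-\sigma}|P(t)|^{-\sigma}.
\end{equation}

Now let $\sigma>1$. We use the oscillation in $t$. In the variable $\lambda=1/(t-s)$,
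\[
\Phi=\lambda|P(s)|^2-\frac{\lambda|P(s')|^2}{1+(s-s')\lambda},\qquad
\Big|\frac{d^2\Phi}{d\lambda^2}\Big|\sim\delta|P(s')|^2 .
\]
Since $P$ is affine and $t-s'\ge1$, we have $|P'|\le|P(t)|+|P(s')|$. Hence
\[
|h(t)|+|h'(t)|\lesssim(1+\delta|P(s')|)\,e^{-c\delta^2|P(t)|^2/2}.
\]
Van der Corput's lemma \cite[Chapter VIII]{St} gives
\begin{align}
\Big|\int_Jk(L(t),t)\,dt\Big|
&\lesssim\delta^{-\frac12}|P(s')|^{-1}\int_J(|h|+|h'|)\,dt\notag\\
&\lesssim\delta^{\frac12-\sigma}\int_J\big(|P(s')|^{-1}|P(t)|^{1-\sigma}+|P(t)|^{-\sigma}\big)\,dt.\label{k2}
\end{align}

\smallskip
\noindent\textit{Integration over the lines.}
For $I_1\sim I_2$ and $I_3\sim I_4$ set
\[
W_{I_1,I_2}=|Vf_{1,I_1}\,Vf_{2,I_2}|,\qquad
N_{I_1,I_2}=\|F_1\|_{L^2(I_1;L^{\rho'})}\|F_2\|_{L^2(I_2;L^{\rho'})},
\]
\[
N'_{I_3,I_4}=\|F_3\|_{L^2(I_3;L^1)}\|F_4\|_{L^2(I_4;L^1)} .
\]
By \eqref{hardy2} and the Cauchy--Schwarz inequality, for $0\le t\le4$,
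\begin{equation}\label{W}
\int W_{I_1,I_2}(L)|P(t)|^{-\sigma}\,dL\lesssim\dist(t,I_1\cup I_2)^{-\sigma}N_{I_1,I_2}.
\end{equation}
We also have
\[
\iint_{I_3\times I_4}\|F_3(s)\|_1\|F_4(s')\|_1\,ds\,ds'\le\delta N'_{I_3,I_4}.
\]
We apply \eqref{husimi} to $B_\delta(F_1,F_2)$, tested against $\overline{B_\delta(F_3,F_4)}$. By \eqref{k1} and \eqref{W}, for $t\in J$,
\[
|\mathcal Q_t|\lesssim\delta^{1-\sigma}\sum N_{I_1,I_2}\sum N'_{I_3,I_4}\lesssim\delta^{1-\sigma}\Pi_2 .
\]
This is the first estimate in \eqref{claim}.

For the second, let $d=\dist(s',I_1\cup I_2)$. H\"older's inequality with exponents $\sigma,\sigma'$ and \eqref{W} show that, for $t\in J$,
\[
\int W_{I_1,I_2}|P(s')|^{-1}|P(t)|^{1-\sigma}\,dL\lesssim d^{-1}N_{I_1,I_2}.
\]
We use this with \eqref{k2} if $d\ge\delta$, and we use \eqref{k1} if $d<\delta$. In both cases,
\[
\int W_{I_1,I_2}(L)\Big|\int_Jk(L(t),t)\,dt\Big|\,dL\lesssim\frac{\delta^{\frac12-\sigma}}{\delta+d}\,N_{I_1,I_2}.
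\]
Therefore, by \eqref{husimi} and Schur's test,
\begin{align*}
\Big|\int_J\mathcal Q_t\,dt\Big|
&\lesssim\delta^{\frac32-\sigma}\sum_{I_1\sim I_2}\sum_{I_3\sim I_4}\frac{N_{I_1,I_2}N'_{I_3,I_4}}{\delta+\dist(I_1,I_3)}\\
&\lesssim\delta^{\frac12-\sigma}\log(1/\delta)\,\|N\|_{\ell^2}\|N'\|_{\ell^2}.
\end{align*}
By H\"older's inequality on each interval, $\|N\|_{\ell^2}\|N'\|_{\ell^2}\lesssim\delta\,\Pi_4$. This proves \eqref{claim}.
\end{proof}

To pass from $\cM f$ back to $e^{it\Delta}f$ we need two known theorems. Fix a Schwartz function $\psi$ such that $\widehat\psi$ is supported in $[-1,1]^n$ and $\sum_{\xi\in\Z^n}|\widehat\psi(\cdot-\xi)|^2=1$. Then the functions $\psi_L$, $L\in\Z^{2n}$, form a Parseval frame for $L^2$. Let $p=2(n+2)/n$.

\smallskip
\noindent\textit{Refined decoupling} \cite[Theorem 4.2]{GIOW}. For every $\varepsilon>0$ there is $\varepsilon_0\in(0,\varepsilon)$ with the following property. Let $\mathcal W\subset\Z^{2n}$ lie in a ball of radius $O(N)$ about the origin. Let the numbers $|c_L|$, $L\in\mathcal W$, be equal up to a factor $2$. Let $Y\subset\R^n\times J$ be a union of boxes of size $1\times\dots\times1\times N^{-1}$, each of which meets at most $H$ of the tubes $\{|x-L(t)|\le N^{\varepsilon_0}\}$, $L\in\mathcal W$. Then
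\begin{equation}\label{refined}
\iint_Y\Big|\sum_{L\in\mathcal W}c_Le^{it\Delta}\psi_L\Big|^p\lesssim N^\varepsilon(H+N^{-1})^{2/n}\sum_{L\in\mathcal W}|c_L|^p .
\end{equation}
This is the cited theorem at scale $N^2$, after the change of variables $(x,t)\mapsto(Nx,N^2t)$. The term $N^{-1}$ accounts for the tails of the packets.

\smallskip
\noindent\textit{Tao's bilinear estimate} \cite{T}. Let $p_0>(n+3)/(n+1)$. Suppose that $\widehat f_1,\widehat f_2$ are supported in cubes of side $\sim N$ at distance $\sim N$ from each other. Then
\begin{equation}\label{tao}
\|e^{it\Delta}f_1\,e^{it\Delta}f_2\|_{L^{p_0}(\R^{n+1})}\lesssim N^{n-\frac{n+2}{p_0}}\|f_1\|_2\|f_2\|_2 .
\end{equation}

\begin{prop}\label{strich}
There is $c=c(n)>0$ such that the following holds. Let $S\subset J$ and $E\subset\R^n\times S$. Put $M=\|f\|_2^2$ and $\mathcal K=\|\cM f\|^2_{L^2(\R^n\times S)}$. Then for all $\varepsilon>0$ and $N\ge1$,
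\[
\iint_E|e^{it\Delta}f|^2\lesssim N^\varepsilon(|E|\,\mathcal K)^{\frac2{n+4}}M^{\frac n{n+4}}+N^{-c}(1+|E|)M .
\]
\end{prop}

\begin{proof}
We may assume that $N\ge8$ is dyadic and that $\varepsilon$ is small. Let $u=e^{it\Delta}f$, $w=(1+|x|)^{-2n}$ and $\Lambda=|u|^2*w$, the convolution being taken in $x$. For $t\in J$ we have $w\lesssim g_t*w$, so $\|\Lambda(t)\|_2\lesssim\|\cM f(t)\|_2$. Since $w\lesssim w*w$, for any $\lambda>0$,
\begin{equation}\label{large}
\iint_{E\cap\{\Lambda>\lambda\}}|u|^2\le\lambda^{-1}\int_S\int|u|^2(|u|^2*w)\lesssim\lambda^{-1}\mathcal K .
\end{equation}
It remains to treat $E_1=E\cap\{\Lambda\le\lambda\}$.

Write $f=\sum c_L\psi_L$ with $c_L=\langle f,\psi_L\rangle$. We first check that, for $t\in J$,
\begin{equation}\label{mult}
\sum_L|c_L|^2w(x-L(t))\lesssim\Lambda(x,t).
\end{equation}
Let
\[
h_\xi(z)=\int u(x,t)e^{-i\xi\cdot x}\,\overline{e^{it\Delta}\psi(x-z)}\,dx .
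\]
By \eqref{packet}, $|c_L|=|h_\xi(L(t))|$ for $L=(x_0,\xi)$. The Fourier transform of $h_\xi$ is supported in $[-1,1]^n$, so $|h_\xi|^2\lesssim|h_\xi|^2*w$. Periodization and Parseval's identity give $\sum_{\xi\in\Z^n}|h_\xi|^2\lesssim|u|^2*w$. Summing first over $x_0\in\Z^n$ and then over $\xi$, we obtain \eqref{mult}.

For a dyadic cube $Q\subset\R^n$, summing over those $L=(x_0,\xi)$ with $\xi\in Q$, we put
\[
u_Q=\sum c_Le^{it\Delta}\psi_L,\qquad M_Q=\sum|c_L|^2,\qquad m_Q=\sum|c_L|^2w(x-L(t)).
\]
We make a Whitney decomposition in frequency as in \cite{TVV}, but stop at scale $N$. Then $|u|^2$ is the sum of the products $u_Q\overline{u_{Q'}}$ over two kinds of pairs. In the first, $Q$ and $Q'$ have side $N$ and are equal or adjacent. In the second, they have side $2^jN$ for some $j\ge0$ and are at distance $\sim2^jN$. To the second kind we apply \eqref{tao} with $\frac{n+3}{n+1}<p_0<\frac{n+2}n$, so that the power of $N$ is negative. This gives
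\begin{equation}\label{whit}
\iint_{E_1}|u|^2\lesssim\sum_Q\iint_{E_1}|u_Q|^2+N^{-c}(1+|E|)M,
\end{equation}
where from now on $Q$ has side $N$.

We claim that for $\mu\ge M_Q/N$,
\begin{equation}\label{level}
\iint_{\{m_Q\le\mu,\ t\in J\}}|u_Q|^p\lesssim N^{C\varepsilon}\mu^{2/n}M_Q .
\end{equation}
By Galilean invariance we may assume that $0\in Q$. We partition $\R^n$ into cubes of side $N$. Over each of them we keep only the packets for which $x_0$ is within $O(N)$ of the cube and $|c_L|\ge N^{-C}M_Q^{1/2}$. If $C$ is large, the discarded packets contribute $O(N^{-1}M_Q^{p/2})$ in total, which is acceptable.

The remaining packets fall into $O(\log N)$ classes, in each of which $|c_L|\sim A$ for some $A$. A box of size $1\times\dots\times1\times N^{-1}$ that meets $\{m_Q\le\mu\}$ meets $O(N^{2n\varepsilon_0}\mu/A^2)$ tubes of the class. Since $p-4/n=2$, \eqref{refined} bounds the contribution of the class by $N^{C\varepsilon}\mu^{2/n}\sum|c_L|^2$. Summing over the classes and the cubes, we get \eqref{level}.

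Let $\widetilde m_Q=m_Q+M_Q/N$. As $m_Q\le M_Q$, only $O(\log N)$ dyadic values of $\mu$ occur. So \eqref{level} gives
\[
\int_J\int|u_Q|^p\,\widetilde m_Q^{-2/n}\lesssim N^{C\varepsilon}M_Q .
\]
By \eqref{mult}, $\sum_Q\widetilde m_Q\lesssim\lambda+M/N$ on $E_1$. H\"older's inequality now yields
\begin{align*}
\sum_Q\iint_{E_1}|u_Q|^2
&\le\Big(\sum_Q\int_J\int|u_Q|^p\,\widetilde m_Q^{-2/n}\Big)^{\frac n{n+2}}\Big(\iint_{E_1}\sum_Q\widetilde m_Q\Big)^{\frac2{n+2}}\\
&\lesssim N^{C\varepsilon}M^{\frac n{n+2}}\big(|E|(\lambda+M/N)\big)^{\frac2{n+2}} .
\end{align*}
We combine this with \eqref{large} and \eqref{whit}, decreasing $c$ if necessary. The result follows by choosing $\lambda$ so that $\lambda^{-1}\mathcal K=M^{\frac n{n+2}}(|E|\lambda)^{\frac2{n+2}}$.
\end{proof}

\section{Sufficiency part: Proof of Theorem \ref{suff}}\label{sec3}

In this section and the next we use the parameters
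\begin{equation}\label{param}
\kappa=\frac12-\frac1r,\qquad \eta=\frac12-\frac n2\Big(\frac1r-\frac1{\tr}\Big),\qquad
\gamma=\frac1{\tq}-\frac12,\qquad \alpha=\frac1q .
\end{equation}
Then $\cD=\frac12+\kappa-2\eta$, and the identity in \eqref{scale} reads
\begin{equation}\label{scale2}
\alpha+\gamma+\eta=n\kappa .
\end{equation}
The remaining hypotheses of Theorem \ref{suff} become
\begin{equation}\label{hyp}
\frac\kappa4<\eta<\kappa,\qquad
\max\{\kappa-2\eta,\ 2\kappa-4\eta\}<\gamma\le\frac{2n-5}4\kappa,\qquad
n\kappa-\eta<\frac12 .
\end{equation}

We will prove the local estimate
\begin{equation}\label{local}
\|TF\|_{L^q(J;L^r)}\lesssim\|F\|_{L^{\tq'}_tL^{\tr'}_x},\qquad \operatorname{supp}F\subset\R^n\times[0,1],
\end{equation}
and then use the following result of Foschi \cite[Sections 3 and 4]{F}. Its proof applies \eqref{local}, rescaled, to the Whitney squares of $\{s<t\}$. These can be taken to be copies of $[0,1]\times[2,3]$ and $[0,1]\times[3,4]$.

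\begin{lem}\label{global}
Fix $r,\tr$. Suppose that \eqref{local} holds for all $(1/q,1/\tq)$ in a neighborhood of a point which satisfies \eqref{scale} and $1/q+1/\tq<1$. Then \eqref{inhomo} holds at that point.
\end{lem}

Let $\mu>0$ and $0<\tau\le2$. We call $F$ a \emph{$(\mu,\tau)$-atom} if $|F|\le1$, each $F(\cdot,s)$ vanishes outside a set of measure at most $\mu$, and $F(\cdot,s)=0$ for $s$ outside a set of measure at most $\tau$. Let $F$ be a $(\mu,\tau)$-atom supported in $\R^n\times[0,1]$, and let $G$ be a $(\nu,\tau')$-atom supported in $\R^n\times J$. We put
\begin{gather*}
\mathcal B=|\langle TF,G\rangle|,\qquad M_0=\tau\mu^{1+\frac2n},\qquad \mathcal B_0=M_0^{1/2}\nu^{1/2}\tau',\\
D=2+\mu+\nu+\frac1\mu+\frac1\nu+\frac1\tau+\frac1{\tau'} .
\end{gather*}
Let $\mathcal R$ be the set of $(\kappa,\eta,\gamma,\alpha)\in\R^4$ such that, for every $\varepsilon>0$ and all such atoms,
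\begin{equation}\label{atom}
\mathcal B\lesssim D^\varepsilon\,\mathcal B_0\,(\mu\nu)^\kappa\mu^{-2\eta/n}\tau^{-\gamma}(\tau')^{-\alpha}.
\end{equation}
By \eqref{param}, the right side equals $D^\varepsilon\tau^{1/\tq'}\mu^{1/\tr'}(\tau')^{1/q'}\nu^{1/r'}$. The set $\mathcal R$ is closed and convex, and we remain in it if we increase $\gamma$ or $\alpha$.

\begin{lem}\label{interior}
If the parameters of $q,r,\tq,\tr\in(1,\infty)$ lie in the interior of $\mathcal R$, then \eqref{local} holds.
\end{lem}

\begin{proof}
We can perturb the four exponents of $\mu,\nu,\tau,\tau'$ in \eqref{atom} independently. Choosing the signs of the perturbations according to the sizes of these numbers, we get \eqref{atom} with $D^\varepsilon$ replaced by $D^{-\varepsilon_1}$ for some $\varepsilon_1>0$.

Let $\|F\|_{L^{\tq'}_tL^{\tr'}_x}=1$. We decompose $F$ first according to the size of $\|F(s)\|_{\tr'}$, and then according to the size of $|F(y,s)|/\|F(s)\|_{\tr'}$. By Chebyshev's inequality this gives
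\[
F=C\sum_{\mu,\tau}\tau^{-1/\tq'}\mu^{-1/\tr'}F_{\mu,\tau},
\]
where $\mu$ and $\tau\le2$ are dyadic and $F_{\mu,\tau}$ is a $(\mu,\tau)$-atom. We decompose $G$ with $\|G\|_{L^{q'}_tL^{r'}_x}=1$ in the same way. Since $D^{-\varepsilon_1}$ is summable over the four dyadic parameters, $|\langle TF,G\rangle|\lesssim1$.
\end{proof}

\begin{lem}\label{points}
Let $n\ge4$ and $\kappa_0=1/(n+4)$. Then $\mathcal R$ contains the origin and the points
\[
P_1=\Big(\frac12,\frac12,-\frac12,0\Big),\qquad
P_2=\kappa_0\Big(1,\frac12,0,\frac n2\Big),\qquad
P_3=\kappa_0\Big(1,\frac14,1,\frac n2+1\Big).
\]
\end{lem}

\begin{proof}
On $J$ we have $TF=e^{it\Delta}f$ with $f=\int_0^1e^{-is\Delta}F(s)\,ds$. The endpoint Strichartz estimate gives $\|f\|_2^2\lesssim M_0$, and hence $\mathcal B\lesssim\mathcal B_0$. So the origin is in $\mathcal R$. The dispersive estimate gives $\mathcal B\lesssim\mu\tau\nu\tau'$, which is \eqref{atom} at $P_1$.

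Let $E=\{G\ne0\}$. Then $|E|\le\nu\tau'$, and $E\subset\R^n\times S$ for a set $S\subset J$ with $|S|\le\tau'$. Since $4/m'=3+(2+\sigma)/n$, Proposition \ref{kakeya} shows that $\mathcal K\lesssim\mathcal K_0$, where
\[
\mathcal K_0=M_0^2\,\mu^{1-\frac{2-\sigma}n}\times
\begin{cases}\tau'&\text{if }0<\sigma<1,\\ \tau^{-1}&\text{if }1<\sigma<3/2.\end{cases}
\]
We apply Proposition \ref{strich} with $N=D^C$. Here $C$ is so large that the second term there is dominated by the resulting bound for the first. By the Cauchy--Schwarz inequality,
\[
\mathcal B\le(\nu\tau')^{1/2}\|e^{it\Delta}f\|_{L^2(E)}
\lesssim D^\varepsilon\,\mathcal B_0\,(\tau')^{-1/2}\big(\nu\tau'\mathcal K_0/M_0^2\big)^{\kappa_0}.
\]
This is \eqref{atom} with $\kappa=\kappa_0$ and $\eta=(2-\sigma)\kappa_0/2$. In the first case $(\gamma,\alpha)=(0,\frac12-2\kappa_0)$, and in the second $(\gamma,\alpha)=(\kappa_0,\frac12-\kappa_0)$. Letting $\sigma$ increase to $1$ and to $3/2$, we obtain $P_2$ and $P_3$.
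\end{proof}

\subsubsection*{\textbf{Proof of Theorem \ref{suff}}}
Assume \eqref{scale2} and \eqref{hyp}. We look for a point $(\kappa,\eta,\gamma_*,\alpha_*)$ in the convex hull of $0,P_1,P_2,P_3$ with $\gamma_*<\gamma$ and $\alpha_*<\alpha$.

\smallskip
\noindent\textit{The case $\eta\le\kappa/2$.}
We take
\[
(n+4)(4\eta-\kappa)P_2+(n+4)(2\kappa-4\eta)P_3 .
\]
The coefficients are nonnegative, and their sum is $(n+4)\kappa$. If $n\ge5$, this is less than $1$ because \eqref{hyp} gives $\kappa<1/(2n-1)$. If $n=4$, it is less than $1$ because $r<8/3$. Here
\[
\gamma_*=2\kappa-4\eta,\qquad \alpha_*=\Big(\frac n2+2\Big)\kappa-4\eta .
\]
So $\gamma_*<\gamma$ by \eqref{hyp}. By \eqref{scale2}, $\alpha_*<\alpha$ means $\gamma<(\frac n2-2)\kappa+3\eta$. This follows from $\gamma\le\frac{2n-5}4\kappa$ and $\eta>\kappa/4$.

\smallskip
\noindent\textit{The case $\eta\ge\kappa/2$.}
We take
\[
2(2\eta-\kappa)P_1+2(n+4)(\kappa-\eta)P_2 .
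\]
The coefficients are nonnegative, and their sum is $2((n+3)\kappa-(n+2)\eta)$. If $n\ge5$, this is at most $2(n\kappa-\eta)<1$, since $3\kappa\le(n+1)\eta$. If $n=4$, it is at most $8\kappa<1$. Here
\[
\gamma_*=\kappa-2\eta,\qquad \alpha_*=n(\kappa-\eta).
\]
Again $\gamma_*<\gamma$. The inequality $\alpha_*<\alpha$ means $\gamma<(n-1)\eta$, which holds because $\frac{2n-5}4<\frac{n-1}2$.

\smallskip
The two constructions agree when $\eta=\kappa/2$. The strict inequalities used in them persist under small changes of $(\kappa,\eta,\gamma,\alpha)$. Hence this point lies in the interior of $\mathcal R$.

We have $\alpha>\alpha_*>0$, $\gamma>-\kappa$, $0<\kappa<1/2$ and $1/r+1/\tr>1-2/n$. Together with $1/q+1/\tq<1$ and $\tr>r$, these show that all four exponents lie in $(1,\infty)$. By Lemma \ref{interior}, \eqref{local} holds at the given exponents and at all nearby ones. Lemma \ref{global} now gives \eqref{inhomo}.
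\qed

\section{Necessary conditions}\label{sec4}

We now prove Theorem \ref{nec}. Assume \eqref{inhomo}, so that \eqref{scale2} holds. In the parameters \eqref{param}, the conditions \eqref{n1}--\eqref{n4} read
\[
2\eta\ge\kappa-\gamma,\qquad 4\eta\ge2\kappa-\gamma,\qquad 4\eta>\kappa,\qquad 3\eta\ge2\kappa-\alpha .
\]
We fix a small constant $c>0$ and then a large constant $A$. Let $K$ be a large integer and $R=AK^4$. By \eqref{scale2},
\begin{equation}\label{Rpower}
R^{-\frac n2+\frac1q+\frac nr}\sim K^{-4(\eta+\gamma)} .
\end{equation}

Each of our forcing terms is a sum of characteristic functions of balls of radius $c$ in $\R^{n+1}$, possibly with signs. The time coordinates of the centers are $1$-separated. If there are $N$ balls, then $\|F\|_{L^{\tq'}_tL^{\tr'}_x}\sim N^{\frac12-\gamma}$.

Let $0\le s_0\le R$, $2R\le t\le4R$ and $\xi=x/(t-s_0)$, with $|\xi|\le1$. For a point $(y,s_0+s)$ with $|y|,|s|\lesssim K^2$, the phase of the kernel is one quarter of
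\begin{equation}\label{phase}
\frac{|x-y|^2}{t-s_0-s}=\frac{|x|^2}{t-s_0}+s|\xi|^2-2y\cdot\xi+\frac{|s\xi-y|^2}{t-s_0-s}.
\end{equation}
The last term is $O(1/A)$, and the first does not depend on $(y,s)$.

\subsubsection*{Proof of \eqref{n1}}
We take $s_0=0$ and the centers $(\frac j2e_1,j)$, $1\le j\le K^2$. On the $j$th ball,
\[
s|\xi|^2-2y\cdot\xi=j(|\xi|^2-\xi_1)+O(c).
\]
So $|TF|\gtrsim R^{-n/2}K^2$ if $||\xi|^2-\xi_1|\le cK^{-2}$ and $\frac14\le|\xi|\le\frac34$. For each $t\in[2R,4R]$ this is a set of measure $\sim R^nK^{-2}$. By \eqref{inhomo} and \eqref{Rpower},
\[
K^{-4(\eta+\gamma)+1+2\kappa}\lesssim K^{1-2\gamma}.
\]
Letting $K\to\infty$, we get $2\eta\ge\kappa-\gamma$.
\qed

\medskip
The other examples are built from train tracks. For $\frac12\le v\le1$ put $h=8\pi K/v^2$. Let $F_{s_0,v}$ be the forcing term with the $K^2$ centers
\[
\Big(\big(\tfrac j2+kh\big)ve_1,\ s_0+j+kh\Big),\qquad 1\le j,k\le K .
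\]
It is supported in $s_0<s<s_0+110K^2$. Write $\xi=(v\omega_1+\epsilon)\omega$ with $\omega\in S^{n-1}$. On the ball with indices $j,k$,
\begin{align*}
s|\xi|^2-2y\cdot\xi&=j(|\xi|^2-v\xi_1)+kh(|\xi|^2-2v\xi_1)+O(c)\\
&=j|\xi|\epsilon+kh\epsilon^2-8\pi kK\omega_1^2+O(c).
\end{align*}
This is $O(c)$ modulo $8\pi$ if $|\epsilon|\le c/K$ and $\omega$ belongs to
\[
\Omega=\Big\{\omega\in S^{n-1}:\ \tfrac12\le\omega_1\le\tfrac34,\ \dist(K\omega_1^2,\Z)\le c/K\Big\}.
\]
The set $\Omega$ has measure $\sim1/K$, and it does not depend on $s_0$ or $v$. By \eqref{phase},
\begin{equation}\label{track}
|TF_{s_0,v}|\gtrsim R^{-n/2}K^2\quad\text{on }E_{s_0,v},
\end{equation}
where
\[
E_{s_0,v}=\big\{(\varrho\,\omega_1\omega,t):\ \omega\in\Omega,\ |\varrho-v(t-s_0)|\le cR/K,\ 2R\le t\le4R\big\}.
\]
The time sections of $E_{s_0,v}$ have measure $\sim R^nK^{-2}$.

We will add train tracks $F_l$ with disjoint time supports. By the inequalities of Minkowski and Khintchine, there are signs such that $F=\sum\pm F_l$ satisfies
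\begin{equation}\label{khin}
\|TF\|_{L^q([2R,4R];L^r)}\gtrsim\Big\|\Big(\sum|TF_l|^2\Big)^{1/2}\Big\|_{L^q([2R,4R];L^r)} .
\end{equation}

\subsubsection*{Proof of \eqref{n2}}
We take $v=1$ and $s_0=R/K+110K^2l$, $0\le l<K$. Since $A$ is large, these values of $s_0$ differ by less than $cR/(2K)$, and $F$ is supported in $R/K\le s\le2R/K$. So the sets $E_{s_0,1}$ have a common part whose time sections have measure $\sim R^nK^{-2}$. By \eqref{track}, \eqref{khin} and \eqref{Rpower},
\begin{equation}\label{ratio}
\|TF\|_{L^q([2R,4R];L^r)}\gtrsim K^{-4(\eta+\gamma)+\frac32+2\kappa},\qquad
\|F\|_{L^{\tq'}_tL^{\tr'}_x}\sim K^{\frac32-3\gamma}.
\end{equation}
Hence $4\eta\ge2\kappa-\gamma$.
\qed

\subsubsection*{Proof of \eqref{n4}}
We apply the pseudo-conformal transformation to the preceding example. For $t<0$ let
\begin{align*}
\widetilde F(x,t)&=|t|^{-\frac n2-2}e^{i|x|^2/4t}F(x/|t|,-1/t),\\
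\widetilde u(x,t)&=|t|^{-\frac n2}e^{i|x|^2/4t}\,TF(x/|t|,-1/t),
\end{align*}
and let $\widetilde F=0$ for $t\ge0$. Then $\widetilde u=T\widetilde F$ for $t<0$. We apply \eqref{inhomo} to $\widetilde F$ and change variables. Using \eqref{scale}, we get
\[
\|t^\beta\,TF\|_{L^q((0,\infty);L^r)}\lesssim\|s^\beta F\|_{L^{\tq'}_sL^{\tr'}_x},\qquad
\beta=n\kappa-2\alpha=\eta+\gamma-\alpha .
\]
In the example, $s\sim R/K$ on the support of $F$, while $TF$ is measured at $t\sim R$. So \eqref{ratio} gives
\[
-4(\eta+\gamma)+2\kappa+\beta\le-3\gamma,
\]
that is, $3\eta\ge2\kappa-\alpha$.
\qed

\subsubsection*{Proof of \eqref{n3}}
If $q\le2$, then $\gamma\le0$ by \eqref{scale}, and \eqref{n1} already gives $4\eta\ge2\kappa>\kappa$. So we assume $q>2$.

To obtain a strict inequality we aim the train tracks along a Besicovitch set. Such sets were used for the kinetic transport equation in \cite{O}. Let $\mathcal C_0\subset[0,1]$ consist of the numbers with digits $0$ and $3$ in base $4$, and let
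\[
\mathcal C=\Big\{\Big(\frac{2a+a'}3,\ 1+a'\Big):\ a,a'\in\mathcal C_0\Big\}\subset[0,1]\times[1,2].
\]
The first coordinate takes every value in $[0,1]$. Since $\mathcal C$ is an affine image of the four-corner Cantor set, almost all of its projections have measure zero \cite[Chapter 10]{M}. By Fubini's theorem, the compact set
\[
\mathcal Z=\{(\varrho,\,s+b\varrho):\ (s,b)\in\mathcal C,\ 0\le\varrho\le5\}
\]
has measure zero. So the measure of its $O(1/K)$-neighborhood tends to $0$ as $K\to\infty$.

We now use all the $\sim K^2$ multiples $s_0$ of $110K^2$ in $[0,R]$. For each of them we choose $b$ with $(s_0/R,b)\in\mathcal C$ and take $v=1/b$. Then $\|F\|_{L^{\tq'}_tL^{\tr'}_x}\sim K^{2-4\gamma}$.

Let $E$ be the union of the sets $E_{s_0,v}$, with time sections $E_t$. On $E$ we have $\omega\in\Omega$, and $(\varrho/R,t/R)$ lies within $O(1/K)$ of $\mathcal Z$. Hence
\[
|E_t|\lesssim R^n/K,\qquad |E|=o(R^{n+1}/K).
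\]
Let $U$ be the square function in \eqref{khin}. By \eqref{track}, $\iint_EU^2\gtrsim K^4R$. Let $1/a=1/2-1/q>0$. By H\"older's inequality, \eqref{khin} and \eqref{inhomo},
\[
K^2R^{1/2}\lesssim\|U\|_{L^q([2R,4R];L^r)}\,\big\||E_t|^\kappa\big\|_{L^a([2R,4R])}
\le o(1)\,K^{2-4\gamma}(R^n/K)^\kappa R^{\frac12-\alpha}.
\]
In view of \eqref{scale2}, this says that $1\le o(1)K^{4\eta-\kappa}$. Therefore $4\eta>\kappa$.
\qed

\end{document}
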